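\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Lv}{\mathcal{L}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}

\title{Excess intersections and holomorphic laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact holomorphic lamination of codimension $p<k/2$ in $\P^k$ consists of a single algebraic leaf. Neither transverse regularity nor an invariant measure is assumed. In particular, $\P^k$ contains no topological Levi-flat hypersurface when $k\ge 3$. The result extends to laminations with a small singular set, to complete immersed submanifolds of bounded curvature, and to simply connected Hermitian manifolds, K\"ahler or not, whose curvature is semi-positive of rank greater than $2p$.
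\end{abstract}

\maketitle

\noindent
{\bf Classification AMS 2020}: 32V40, 37F75, 32S65, 53C55.

\tableofcontents

\section{Introduction}

A basic question in complex geometry and in the theory of foliations is whether a compact subset of $\P^k$ filled by complex manifolds of small codimension has to be algebraic. It goes back to Camacho-Lins Neto-Sad \cite{CLS} for the minimal sets of foliations; see \cite{Ghys,FS,Kaufmann} for laminations. The known answers require some regularity in the directions transverse to the leaves, and most of them concern codimension one.

The purpose of this paper is to answer the question in every codimension $p<k/2$, with no transverse regularity, and then to extend the answer to a class of Hermitian manifolds which need not be K\"ahler.

Let $X$ be a compact connected complex manifold of dimension $k$, let $W\subset X$ be open, and let $1\le p<k$. Denote by $\B^j$ the unit ball of $\C^j$. A \emph{lamination of codimension $p$ in $W$} is a non-empty closed subset $\Lambda$ of $W$, partitioned into connected injectively immersed complex manifolds of dimension $k-p$, called \emph{leaves}, with the following property. Each point of $\Lambda$ is the center of a holomorphic chart $\B^{k-p}\times\B^p\Subset W$, whose coordinates extend near its closure, and has a neighborhood $O$ such that the leaf through any $a\in\Lambda\cap O$ contains, as an open subset, the graph of a holomorphic map $\B^{k-p}\to\B^p$ passing through $a$. These graphs are the \emph{plaques}. Nothing is assumed about their dependence on $a$.

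Denote by $\Hc^s$ the $s$-dimensional Hausdorff measure. Our first main result is contained in Theorem \ref{th_proj} below.

\begin{theorem}\label{th_1}
Assume that $k>2p$. Then every lamination of codimension $p$ in $\P^k$ consists of one compact leaf.

More generally, let $E\subset\P^k$ be a closed set with $\Hc^{2(k-2p-1)}(E)=0$. Then every lamination of codimension $p$ in $\P^k\setminus E$ has only one leaf, and this leaf is $V\setminus E$ for an irreducible algebraic set $V$.
\end{theorem}

Thus, for $k\ge 3$, no compact topological real hypersurface of $\P^k$ is laminated by complex hypersurfaces. By Frobenius' theorem, it also follows that a compact Levi-flat CR submanifold of $\P^k$ of class $\mathcal C^2$ and of CR dimension $>k/2$ is a complex submanifold. To our knowledge, the closest earlier results are the following.

$\bullet$ Lins Neto \cite{LN} excluded, for $k\ge3$, real analytic Levi-flat hypersurfaces and exceptional minimal sets of holomorphic foliations of codimension one.

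$\bullet$ Siu \cite{Siu} excluded smooth Levi-flat hypersurfaces for $k\ge 3$, and Cao-Shaw \cite{CS} lowered the regularity to Lipschitz.

$\bullet$ Levi-flat submanifolds of higher codimension were treated by Ni-Wolfson \cite{NW} in the real analytic case, and by Brinkschulte \cite{Br} in the smooth case under a condition on the normal bundle.

$\bullet$ Using densities of currents, Kaufmann \cite{Kaufmann} showed that a transversally Lipschitz lamination with $2p\le k$ has no invariant transverse measure other than those carried by compact leaves.

When $k<2p$, there are laminations without compact leaves, see Remark \ref{re_sharp}. So the only case left is $k=2p$. It includes the well-known problem in $\P^2$, and \emph{we do not settle it}.

Now fix a Hermitian metric on $X$, and let $\Theta$ be its Chern curvature. For a tangent vector $e$, consider the Hermitian form $R_e(\xi):=\langle\Theta(\xi,\bar\xi)e,e\rangle$. We say that the curvature is \emph{semi-positive of rank at least $\ell$} if $R_e$ is semi-positive of rank at least $\ell$ for every $e\ne0$. Our second main result follows from Theorem \ref{th_herm}.

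\begin{theorem}\label{th_2}
Let $X$ be a simply connected compact Hermitian manifold whose curvature is semi-positive of rank at least $2p+1$.

$(i)$ Every lamination of codimension $p$ in $X$ consists of one compact leaf.

$(ii)$ Let $f:M\to X$ be a holomorphic immersion of codimension $p$ with $M$ connected. If the induced metric is complete and the second fundamental form is bounded, then $M$ is compact and $f$ is an embedding.
\end{theorem}

One can take $\ell=k$ for $\P^k$, $\ell=k-1$ for the quadric of dimension $k$, and $\ell=n-1$ for the Grassmannians of $\C^n$. The theorem also applies to non-K\"ahler manifolds, see Remark \ref{re_nonkahler}. For \emph{compact} $M$, Assertion $(ii)$ is due to Fulton-Hansen \cite{FH} in $\P^k$, and Fang-Mendon\c ca \cite{FM} proved a version for positively curved K\"ahler manifolds; see \cite{FL,Halic} for related algebraic results. Here compactness is part of the conclusion. The bound on the second fundamental form cannot be dropped, because the ball contains complete complex hypersurfaces \cite{Gl}.

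Our argument has some resemblance to Vu's treatment of excess intersections \cite{Vu}, which builds on the densities of Dinh-Sibony \cite{DS}. There, one blows up the diagonal $\Delta$ of $X^2$ and controls what happens near $\Delta$ by a logarithmic potential of the exceptional hypersurface. This detects components which are invisible in the set-theoretic intersection, and it does not require $X$ to be K\"ahler. Here we consider $L\times L$, for a leaf $L$. This manifold meets $\Delta$, with excess, along its own diagonal. If $L$ is not compact, it has further sheets which come arbitrarily close to $\Delta$ without meeting it. As a lamination need not carry a closed current, the estimates of \cite{Vu} are not available to us. We use a similar potential as a Morse function, and prove that these sheets do not exist.

Several ingredients are classical. The passage from connectedness near the diagonal to injectivity comes from \cite{FH}, and the linearization of the diagonal is Deligne's, see \cite{FL}. The index estimate on the space of paths follows Frankel \cite{Fr} and Schoen-Wolfson \cite{SW}. The perturbation by a slowly varying proper function is in the spirit of Omori \cite{Om}.

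Section \ref{sec_uniform} contains the tools which replace the compactness of $M$. Theorem \ref{th_1} is proved in Section \ref{sec_proj} and Theorem \ref{th_2} in Section \ref{sec_herm}. The last two sections are independent of each other.

\section{Uniform immersions}\label{sec_uniform}

Let $X$ be a compact connected Hermitian manifold with Riemannian distance $\dist$, and let $W\subset X$ be open. Let $f:M\to W$ be a holomorphic immersion of a connected complex manifold. We equip $M$ with the induced metric, and denote by $d_M$ its distance and by $B(x,r)$ its \emph{closed} balls.

Real tangent vectors are identified with vectors of type $(1,0)$. The Levi form of a real function $u$ is $\Lv u(\xi):=\partial\bar\partial u(\xi,\bar\xi)$. The \emph{index} of a critical point, degenerate or not, is the number of negative eigenvalues of the Hessian.

\begin{definition}\label{def_uniform}
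The immersion $f$ is \emph{uniform} if for every compact set $K\subset W$ there are $r>0$ and $C\ge1$ such that, for every $x\in f^{-1}(K)$, the ball $B(x,r)$ is compact and
\begin{equation}\label{eq_uniform}
d_M(y,y')\le C\dist\big(f(y),f(y')\big)\quad\text{for all } y,y'\in B(x,r).
\end{equation}
\end{definition}

\begin{lemma}\label{le_examples}
The inclusion of a leaf of a lamination in $W$ is uniform. So is every holomorphic immersion $f:M\to X$ with complete induced metric and bounded second fundamental form.
\end{lemma}

\proof
Cover $K\cap\Lambda$ by finitely many sets $O$ as in the definition of a lamination. We can assume that each of them lies over $\frac14\B^{k-p}$ in its chart. In these charts the metric and the distance of $X$ are comparable to the Euclidean ones. For $a\in\Lambda\cap O$, let $P$ be the part of the plaque through $a$ lying over the closure of $\frac12\B^{k-p}$. It is compact, and its slope is bounded independently of $a$ by Cauchy's inequalities. By lifting segments, we obtain \eqref{eq_uniform} for all $y,y'\in P$, with $C$ independent of $a$. A path in the leaf which starts at $a$ and leaves $P$ has a projection of Euclidean length at least $1/4$. Hence $B(a,r)\subset P$ for some $r>0$ independent of $a$. This proves the first assertion.

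In the second case, closed balls are compact by the Hopf-Rinow theorem. Embed $X$ isometrically in a Euclidean space. The image of a unit speed minimizing geodesic of $M$ has Euclidean acceleration at most a constant $\kappa>0$. If its length $s$ is at most $1/\kappa$, its endpoints are at distance at least $s-\kappa s^2/2\ge s/2$. So we can take $r=1/(2\kappa)$ and $C=2$.
\endproof

In the next two lemmas, $f$ is uniform, $U$ is an open set contained in a compact set $K\subset W$, the constants $r,C$ are those attached to $K$, and $M'$ is a connected component of $f^{-1}(U)$. The first lemma uses the fact that the diagonal of $M'\times M'$ is isolated from the other sheets passing near $\Delta$.

\begin{lemma}\label{le_criterion}
Assume that there is $\epsilon>0$ with the following property. Every $(x,y)\in M'\times M'$ with $\dist(f(x),f(y))<\epsilon$ can be joined to the diagonal by a path $(x_t,y_t)$ in $M'\times M'$ along which $\dist(f(x_t),f(y_t))<r/C$. Then $f$ maps $M'$ isomorphically onto a closed submanifold of $U$.
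\end{lemma}

\proof
By \eqref{eq_uniform}, the continuous function $d_M(x_t,y_t)$ never takes the value $r$. As it vanishes at one end of the path, it remains smaller than $r$. Applying \eqref{eq_uniform} again, we get
$$d_M(x,y)\le C\dist\big(f(x),f(y)\big)$$
whenever $x,y\in M'$ and $\dist(f(x),f(y))<\epsilon$. In particular, $f$ is injective on $M'$.

Suppose that $x_j\in M'$ and that $f(x_j)$ converges in $U$. Then $(x_j)$ is a Cauchy sequence for $d_M$. It eventually lies in one compact ball, so it converges to a point of $f^{-1}(U)$. This point belongs to $M'$ because $M'$ is closed in $f^{-1}(U)$. Hence $f:M'\to U$ is a proper injective immersion.
\endproof

\begin{lemma}\label{le_exhaustion}
There is a smooth function $h\ge0$ on $M'$ such that $dh$ and $\Lv h$ are bounded and the sets $\{h\le t\}$ are relatively compact in $M$.
\end{lemma}

\proof
Put $s:=r/(4C)$. Choose a maximal family $(x_i)$ in $M'$ such that $d_M(x_i,x_j)\ge s$ for $i\ne j$. For $x\in M'$, the points $x_i$ in $B(x,r)$ have $(s/C)$-separated images in $X$. So their number is bounded independently of $x$.

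Let $\theta\ge0$ be a smooth function on $X^2$, equal to $1$ where $\dist\le s$ and to $0$ where $\dist\ge2s$. Put $\theta_i(x):=\theta(f(x_i),f(x))$ on $B(x_i,r)$, and $\theta_i:=0$ elsewhere. By \eqref{eq_uniform}, $\theta_i$ is supported in $B(x_i,r/2)$, hence is smooth. Since $f$ is a holomorphic isometric immersion, $d\theta_i$ and $\Lv\theta_i$ are bounded independently of $i$. By maximality of the family, $\sum\theta_i\ge1$ on $M'$.

Join $i$ and $j$ by an edge when $d_M(x_i,x_j)\le r$. This graph is locally finite. It is connected, because the open sets $\{\theta_i>0\}$ cover the connected set $M'$, and two of them can meet only if their indices are adjacent. Let $n_i$ be the distance in the graph from $i$ to a fixed vertex, and put
$$h:=\frac{\sum n_i\theta_i}{\sum\theta_i}\cdot$$
The indices $i$ for which the support of $\theta_i$ contains a given point of $M'$ are bounded in number, and the corresponding $n_i$ differ by at most $1$. Subtracting one of these $n_i$ from $h$, we obtain the bounds on $dh$ and $\Lv h$. Finally, $\{h\le t\}$ is contained in the union of the finitely many balls $B(x_i,r)$ with $n_i\le t$.
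\endproof

We also need two facts from Morse theory.

\begin{lemma}\label{le_levi}
If the Levi form of $F$ at a critical point is negative definite on a complex subspace of dimension $2$, then this critical point has index at least $2$.
\end{lemma}

\proof
Otherwise, the Hessian is non-negative on a real hyperplane of this subspace, hence on a complex line. This contradicts the identity $\Hess F(\xi)+\Hess F(i\xi)=4\Lv F(\xi)$.
\endproof

In the following statement, the function $w$ only serves to provide compactness. The conclusion concerns the sublevel sets of $u$, which need not be compact.

\begin{proposition}\label{pro_morse}
Let $u,w$ be smooth real functions on a manifold $N$, and let $s_0<s_1$ and $b$ be real numbers. Assume that

$(i)$ the set $Q:=\{u+w\le b+2\}$ is compact;

$(ii)$ for every $\lambda\in(0,1]$, every critical point of $u+\lambda w$ in $Q\cap\{u>s_0\}$ has index at least $2$.

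\noindent
If two points of $\{u\le s_0\}$ are joined by a path in $\{u+w<b\}$, then they are joined by a path in $\{u<s_1\}$.
\end{proposition}

\proof
Fix a Riemannian metric on $N$ and a regular value $s\in(s_0,s_1)$ of $u$. Put $Q_s:=Q\cap\{u\ge s\}$ and, for a constant $T>0$,
$$g(t):=t+1-e^{-T(t-s)},\qquad F:=g(u)+w.$$
We have $g'\ge1$, $g''<0$, and $u+w\le F\le u+w+1$ on $Q_s$. Since $g'(s)=1+T$, we can choose $T$ so large that
\begin{equation}\label{eq_transverse}
\langle\nabla F,\nabla u\rangle>0\quad\text{on } Q\cap\{u=s\}.
\end{equation}
A critical point of $F$ in $Q_s$ is a critical point of $u+\lambda w$, where $\lambda$ is the value of $1/g'(u)$ at that point. There we have
$$\Hess F=\lambda^{-1}\Hess(u+\lambda w)+g''(u)\,du\otimes du.$$
So its index is at least $2$. As $Q_s$ is compact, this property and \eqref{eq_transverse} persist under small $\mathcal C^2$ perturbations. Thus they hold for some Morse function $F_1$ with $|F_1-F|<1/2$ on $Q$.

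Consider the trajectory of $-\nabla F_1$ starting at a point where $u\ge s$ and $u+w<b$. As long as it stays in $Q_s$, it satisfies $F_1<b+3/2$, hence $u+w<b+2$. So either it reaches $\{u=s\}$ in finite time, or it stays in $Q_s$ and converges to a critical point. The points with the second behavior lie in the stable manifolds of finitely many non-degenerate critical points of index at least $2$. They are therefore contained in a countable union of submanifolds of codimension at least $2$. After a small perturbation fixing its endpoints, the given path avoids these points.

Replace each point of the path at which $u\ge s$ by the first point where its trajectory meets $\{u=s\}$, and leave the other points unchanged. By \eqref{eq_transverse} for $F_1$, the crossings are transverse. So the hitting time is continuous, and it vanishes on $\{u=s\}$. We obtain a continuous path in $\{u\le s\}$ with the same endpoints.
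\endproof

\section{Laminations in projective spaces}\label{sec_proj}

We normalize the Fubini-Study metrics so that they are given by the Levi form of $\log|z|^2$. Let $A\subset\P^k$ be a linear subspace of dimension $m$. Choose unitary homogeneous coordinates $[z:\zeta]$, with $z\in\C^{m+1}$ and $\zeta\in\C^{k-m}$, in which $A=\{\zeta=0\}$. On $\{z\ne0\}$, put
$$\pi[z:\zeta]:=[z:0],\qquad \phi:=\frac{|\zeta|^2}{|z|^2},\qquad U_\delta:=\{\phi<\delta\}.$$
For laminations without singularities it suffices to take $A=\P^k$. In that case $\pi$ is the identity, $\phi=0$ and $U_\delta=\P^k$.

Let $a=[z_0:\zeta_0]\in U_\delta$ with $|z_0|=1$. Denote by $H_a$ the tangent space at $a$ of the $m$-dimensional linear subspace
$$A_a:=\big\{[z:\langle z,z_0\rangle\zeta_0]:\ z\in\C^{m+1}\setminus\{0\}\big\}.$$
A vector $\xi\in H_a$ is represented by $(v,0)$ with $v\perp z_0$, so $|\xi|^2=|d\pi(\xi)|^2/(1+|\zeta_0|^2)$. Moreover, the restriction of $\phi$ to $A_a$ is maximal at $a$. Putting $\psi:=1/(\delta-\phi)$ on $U_\delta$, we obtain
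\begin{equation}\label{eq_horizontal}
|\xi|\le|d\pi(\xi)|\quad\text{and}\quad\Lv\psi(\xi)\le0\qquad\text{for }\xi\in H_a.
\end{equation}

Here is the main step of the proof.

\begin{proposition}\label{pro_tube}
Assume that $m\ge2p+1$. Let $W$ be a neighborhood of $A$ and $f:M\to W$ a uniform immersion of codimension $p$. If $\delta$ is small enough, then $f$ maps each connected component of $f^{-1}(U_\delta)$ isomorphically onto a closed submanifold of $U_\delta$.
\end{proposition}

\proof
Fix $\delta_0$ such that $K:=\overline{U}_{\delta_0}\subset W$, and let $r,C$ be the constants attached to $K$. Take $\delta\le\delta_0$ so small that
\begin{equation}\label{eq_thin}
\dist(a,\pi(a))<\frac{r}{3C}\quad\text{for } a\in U_\delta.
\end{equation}
Let $M'$ be a component of $f^{-1}(U_\delta)$. We will check the hypothesis of Lemma \ref{le_criterion}.

Put $g:=\pi\circ f:M'\to A\simeq\P^m$ and
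$$N:=\big\{(x,y,[z:z'])\in M'\times M'\times\P^{2m+1}:\ z,z'\ne0,\ [z]=g(x),\ [z']=g(y)\big\}.$$
This is a $\C^*$-bundle over $M'\times M'$, hence a connected complex manifold. Denote by $\Omega,\omega_1,\omega_2$ the semi-positive Hermitian forms on $N$ obtained by pulling back the Fubini-Study metrics by $[z:z']$, $[z]$ and $[z']$ respectively. Consider the functions
$$\tau:=\frac{|z-z'|^2}{|z|^2+|z'|^2},\qquad v:=\log\frac{(|z|^2+|z'|^2)^2}{|z|^2|z'|^2}\ge0.$$
The linear subspace $\{z=z'\}$ of $\P^{2m+1}$ plays the role of the diagonal. Its blowup is fibered over $\P^m$ by $[z-z']$, and $\log\tau$ is, up to a constant factor, a potential of the exceptional hypersurface. Let $\omega_3$ be the pull-back of the Fubini-Study metric by $[z-z']$. Then, on $\{\tau>0\}$,
\begin{equation}\label{eq_levi}
\Lv\log\tau=\omega_3-\Omega,\qquad \Lv v=2\Omega-\omega_1-\omega_2.
\end{equation}

Choose $s_1$ such that $\log\tau<s_1$ implies $\dist([z],[z'])<r/(3C)$, and put $s_0:=s_1-1$. Let $u$ be a smooth increasing function of $\tau\in[0,2]$ which equals $\log\tau$ for $\tau\ge e^{s_0}$. Let $h$ be given by Lemma \ref{le_exhaustion}. After multiplying $h$ by a positive constant, we can assume that $\Lv h(\xi)\le|\xi|^2$. Put
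$$w:=\frac14\big(v+h(x)+h(y)\big)+\psi(f(x))+\psi(f(y)).$$
All the terms in this sum are non-negative. An upper bound for $w$ confines $x$ and $y$ to a compact subset of $M'$, and $|z|/|z'|$ to a compact subset of $(0,\infty)$. Since $u$ is bounded, every sublevel set of $u+w$ is compact.

Fix a point of $\{u>s_0\}$. For a tangent vector of $N$ at this point, let $\xi\in T_xM$ and $\xi'\in T_yM$ be its projections. The vectors satisfying
\begin{equation}\label{eq_S}
df(\xi)\in H_{f(x)}\quad\text{and}\quad df(\xi')\in H_{f(y)}
\end{equation}
form a complex space of dimension at least $2(m-p)+1$. Let $S$ be the subspace of those which are also in the kernel of the differential of $[z-z']$. Then
$$\dim S\ge 2(m-p)+1-m\ge2.$$
The form $\Omega$ is positive definite on $S$. Indeed, if a vector of $S$ has zero image in the tangent space of $\P^{2m+1}$, then $dg(\xi)=dg(\xi')=0$. So $\xi=\xi'=0$ by \eqref{eq_horizontal}, and the vector is zero.

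On $S$ we have $\omega_3=0$. By \eqref{eq_horizontal} and \eqref{eq_S}, the Levi form of $h(x)+h(y)$ on $S$ is at most $\omega_1+\omega_2$, and that of $\psi(f(x))+\psi(f(y))$ is non-positive. Hence \eqref{eq_levi} gives $\Lv u=-\Omega$ and $\Lv w\le\Omega/2$ on $S$. It follows that
$$\Lv(u+\lambda w)\le-\frac12\,\Omega\quad\text{on } S,\qquad\text{for }0<\lambda\le1.$$
By Lemma \ref{le_levi}, Proposition \ref{pro_morse} applies for every $b$. As $N$ is connected, any two points of $\{u\le s_0\}$ are joined by a path in $\{u<s_1\}$.

Since $\pi$ is uniformly continuous on $K$, there is $\epsilon>0$ such that every $(x,y)\in M'\times M'$ with $\dist(f(x),f(y))<\epsilon$ lifts to a point of $\{u\le s_0\}$. Join this point, inside $\{u<s_1\}$, to the point $(x,x,[z:z])$ with $[z]=g(x)$. Let $(x_t,y_t)$ be the projection of this path. By the choice of $s_1$ and \eqref{eq_thin}, we have $\dist(f(x_t),f(y_t))<r/C$. Lemma \ref{le_criterion} now gives the result.
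\endproof

The next lemma is a special case of the continuation theorems of Barth and Rossi \cite{Ba,Ro}. We include a proof by the usual Poincar\'e-Siegel count.

\begin{lemma}\label{le_algebraic}
Let $Y$ be a closed connected submanifold of codimension $p$ of an open set $U\subset\P^k$. Assume that $U$ contains a linear subspace of dimension $m>p$ which meets $Y$. Then $Y$ lies in an irreducible algebraic set of codimension $p$.
\end{lemma}

\proof
Let $a$ be a point of $Y$ on this subspace. The $m$-planes through $a$ which are contained in $U$ and are transverse to $Y$ at $a$ form a non-empty open family. For a plane $B$ in this family, $Y\cap B$ is algebraic by Chow's theorem, and is smooth of dimension $m-p\ge1$ at $a$. Let $Y_B$ be its irreducible component through $a$.

Fix one such plane $B_0$. By the implicit function theorem, $a$ has a neighborhood $O$ such that $Y\cap B\cap O\subset Y_B$ for all $B$ close to $B_0$. Pick $a'\in Y_{B_0}\cap O$ different from $a$. Every point of $Y$ close to $a'$ lies on some $B$ close to $B_0$. So the union of the $Y_B$ has non-empty interior in $Y$. By Baire's theorem, there is an integer $D$ such that the union of those $Y_B$ of degree at most $D$ lies in no proper analytic subset of $Y$.

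Consider a homogeneous polynomial of degree $n$ whose restriction to $Y$ vanishes at $a$ to order greater than $nD$. By B\'ezout's theorem, it vanishes on all these $Y_B$, hence on $Y$. Thus the Hilbert function of the Zariski closure of $Y$ is $O(n^{k-p})$, and this closure has dimension $k-p$. It is irreducible because $Y$ is a connected manifold.
\endproof

The following result implies Theorem \ref{th_1}.

\begin{theorem}\label{th_proj}
Let $k>2p$, and let $E\subset\P^k$ be a closed set with $\Hc^{2(k-2p-1)}(E)=0$.

$(i)$ The image of a uniform immersion $f:M\to\P^k\setminus E$ of codimension $p$ lies in an irreducible algebraic set of codimension $p$. If $E$ is empty, then $M$ is compact and $f$ is an embedding.

$(ii)$ A lamination of codimension $p$ in $\P^k\setminus E$ has only one leaf, which is $V\setminus E$ for an irreducible algebraic set $V$.
\end{theorem}

\proof
Put $m:=2p+1$ and $q:=k-m$. Every point outside $E$ lies on an $m$-plane disjoint from $E$. Indeed, suppose that a $j$-plane with $j<m$ is disjoint from $E$. The projection from it is Lipschitz on $E$, and takes values in $\P^{k-j-1}$, where $k-j-1\ge q$. The image of $E$ has zero $\Hc^{2q}$ measure, so it misses a point. This point defines a $(j+1)$-plane which contains the given one and is disjoint from $E$.

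Choose such an $m$-plane $A$ through a point $f(x)$. Apply Proposition \ref{pro_tube} to the component $M'$ of $f^{-1}(U_\delta)$ containing $x$, and then Lemma \ref{le_algebraic} to $f(M')$. We find that $f(M')$ lies in an irreducible algebraic set of codimension $p$. So does $f(M)$, by analytic continuation. If $E$ is empty, Proposition \ref{pro_tube} with $A=\P^k$ shows that $f$ is a closed embedding. This proves $(i)$.

Let $L$ be a leaf of a lamination $\Lambda$ as in $(ii)$. By $(i)$ and Lemma \ref{le_examples}, it lies in an irreducible algebraic set $V$ of the same dimension. In a chart of the lamination, every plaque of $L$ is an irreducible component of the trace of $V$ on the chart, and these components form a locally finite family. Since $\Lambda$ is closed in $\P^k\setminus E$, it follows that $L$ is closed in $\P^k\setminus E$. Also, $L\cap V_{\rm reg}$ is a non-empty open subset of $V_{\rm reg}$. As $\Hc^{2(k-p)-1}(E)=0$, the set $V_{\rm reg}\setminus E$ is connected. It is therefore contained in $L$, and taking closures gives $L=V\setminus E$.

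If $V'\setminus E$ were another leaf, we would have $V\cap V'\subset E$. But $V\cap V'$ is non-empty of dimension at least $k-2p=q+1$. This contradicts $\Hc^{2q}(E)=0$.
\endproof

\begin{corollary}
Let $L$ be a leaf of a singular holomorphic foliation of codimension $p<k/2$ on $\P^k$. If $L$ lies in no algebraic set of codimension $p$, then the set $E$ of singular points of the foliation in $\overline L$ satisfies $\Hc^{2(k-2p-1)}(E)>0$.
\end{corollary}

\proof
The set $\overline L\setminus E$ is a lamination in $\P^k\setminus E$. Apply Theorem \ref{th_proj}.
\endproof

\begin{remark}\label{re_sharp}\rm
Theorem \ref{th_1} fails for every $k<2p$. This is shown by solenoids, as in \cite{FSW} for leaves of dimension one. Let $T$ be an abelian variety of dimension $k-p<k/2$, and let $\mu$ be the multiplication by $2$ on $T$. The pull-backs by $\mu^j$ of the cube of an ample line bundle are very ample, so $k+1$ general sections of each of them embed $T$. Hence there are embeddings $f_j:T\to\P^k$ with $f_{j+1}$ as close as we wish to $f_j\circ\mu$. If the errors decrease fast enough, the $f_j$ converge to an embedding of the inverse limit of $(T,\mu)$. Its image is a lamination whose leaves are copies of $\C^{k-p}$.

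Note also that the cone over a lamination of codimension $p$ in $\P^{2p}$ is a lamination in the complement of a $(k-2p-1)$-plane of $\P^k$. So a version of Theorem \ref{th_1} in which $E$ has only finite $\Hc^{2(k-2p-1)}$ measure would settle the case $k=2p$.
\end{remark}

\section{Laminations in Hermitian manifolds}\label{sec_herm}

In this section, $X$ is a compact connected Hermitian manifold whose curvature is semi-positive of rank at least $2p+1$. Let $\iota$ be the injectivity radius of the underlying Riemannian metric. The potential used above will be replaced by the energy of paths, which we handle through broken geodesics as in \cite{Mi}.

Let $f_1:M_1\to X$ and $f_2:M_2\to X$ be holomorphic immersions of codimension $p$. For $n\ge2$, consider the points $(x,a_1,\dots,a_{n-1},y)$ of $M_1\times X^{n-1}\times M_2$, and put $a_0:=f_1(x)$ and $a_n:=f_2(y)$. Let $N_n$ be the open set where $\dist(a_{j-1},a_j)<\iota$ for every $j$. The function
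$$u:=n\sum_{j=1}^n\dist(a_{j-1},a_j)^2$$
is smooth on $N_n$. It is the energy $\int_0^1|\dot\gamma|^2dt$ of the broken geodesic $\gamma$ with $\gamma(j/n)=a_j$, and it satisfies $u\ge\dist(a_0,a_n)^2$.

\begin{proposition}\label{pro_index}
For all $s,b>0$ there is $\eta>0$, depending only on $X,s,b$, with the following property. Let $w$ be a smooth function on $M_1\times M_2$ such that $|\partial w(\xi)|\le\eta|\xi|$ and $\Lv w(\xi)\le\eta|\xi|^2$ for all $\xi$. Then every critical point of $u+w$ in $N_n$ at which $s\le u\le b$ has index at least $2$.
\end{proposition}

\proof
Varying $a_1,\dots,a_{n-1}$, we see that the curve $\gamma$ attached to the critical point is an unbroken geodesic, with $|\dot\gamma|^2=u$. The geodesics with $s\le|\dot\gamma|^2\le b$ form a compact family. The constants $c_j>0$ below depend only on $X,s,b$.

Let $\Gamma$ be the matrix of the Chern connection in local holomorphic coordinates. For a vector field $V$ along $\gamma$, put
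$$DV:=\dot V+\Gamma(V)\dot\gamma.$$
This operator is complex linear and does not depend on the coordinates: it is the covariant derivative of $V$, corrected by the torsion.

By the curvature hypothesis and compactness, there is a complex subspace $P\subset T_{\gamma(0)}X$ of dimension $2p+1$ on which $R_{\dot\gamma(0)}(\xi)\ge c_1|\xi|^2$. Let $S$ be the space of the fields $V$ such that
$$DV=\mu\dot\gamma\ \text{ for some constant }\mu\in\C,\qquad V(0)\in P\cap df_1(T_xM_1),\qquad V(1)\in df_2(T_yM_2).$$
A solution of the differential equation is determined by $(V(0),\mu)$, which can be prescribed freely. Hence $\dim S\ge(2p+1)+1-2p=2$. Moreover,
\begin{equation}\label{eq_ode}
\|V\|_{\mathcal C^1}\le c_2\big(|V(0)|+|\mu|\big).
\end{equation}

Choose a smooth family of germs of \emph{holomorphic} maps $\Phi_t:(T_{\gamma(t)}X,0)\to(X,\gamma(t))$, tangent to the identity, such that $\Phi_0$ sends $df_1(T_xM_1)$ into the image of the germ $(M_1,x)$, and similarly for $\Phi_1$ and $(M_2,y)$. To obtain it, cover $\gamma$ by a chain of charts, the first and the last of which make these germs linear. Take $\Phi_t(\xi)=\gamma(t)+\xi$ in each chart, and interpolate on the overlaps by convex combinations depending on $t$.

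For $V\in S$ near $0$, put $\gamma_V(t):=\Phi_t(V(t))$. Its endpoints are $f_1(x_V)$ and $f_2(y_V)$, where $x_V$ and $y_V$ are holomorphic in $V$. Define
$$G(V):=\int_0^1|\dot\gamma_V|^2dt+w(x_V,y_V).$$
Sampling $\gamma_V$ at the times $j/n$ gives a point $\sigma(V)\in N_n$, depending smoothly on $V$. We have $G\ge(u+w)\circ\sigma$, with equality at $0$. So $0$ is a critical point of $G$, and the Hessian of $G$ dominates the pull-back of that of $u+w$. By Lemma \ref{le_levi}, it is enough to prove that $\Lv G$ is negative definite at $0$.

For fixed $t$, the vector $\dot\gamma_V(t)$ is a holomorphic section of the pull-back of $TX$ by the holomorphic map $V\mapsto\gamma_V(t)$. Its covariant derivative at $0$ in the direction $V$ is $DV(t)$. Let $\xi$ be the tangent vector of $M_1\times M_2$ defined by $(V(0),V(1))$. The usual formulas for the squared norm of a holomorphic section give
\begin{align}
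0=\partial G(V)&=\int_0^1\langle DV,\dot\gamma\rangle\,dt+\partial w(\xi)=\mu u+\partial w(\xi),\label{eq_first}\\
\Lv G(V)&=\int_0^1\big(|DV|^2-R_{\dot\gamma}(V)\big)\,dt+\Lv w(\xi).\label{eq_second}
\end{align}
They do not require the metric to be K\"ahler.

If $\eta$ is small, \eqref{eq_ode} and \eqref{eq_first} yield $|\mu|\le c_3\eta|V(0)|$. So $\|V\|_{\mathcal C^1}\le c_4|V(0)|$, and $V(0)\ne0$ unless $V=0$. The function $t\mapsto R_{\dot\gamma(t)}(V(t))$ is non-negative, is at least $c_1|V(0)|^2$ at $t=0$, and has a derivative bounded by $c_5|V(0)|^2$. Its integral is therefore at least $c_6|V(0)|^2$. By \eqref{eq_second},
$$\Lv G(V)\le\big(bc_3^2\eta^2-c_6+2c_4^2\eta\big)|V(0)|^2.$$
This is negative for $V\neq 0$ when $\eta$ is small enough.
\endproof

Together with Lemma \ref{le_examples}, the following result gives Theorem \ref{th_2}.

\begin{theorem}\label{th_herm}
Assume moreover that $X$ is simply connected. Then every uniform immersion $f:M\to X$ of codimension $p$ is an embedding of a compact manifold, and every lamination of codimension $p$ in $X$ consists of one compact leaf.
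\end{theorem}

\proof
We use Section \ref{sec_uniform} with $U=K=W=X$ and $M'=M$, and the above construction with $f_1=f_2=f$. Put $\epsilon:=r/(2C)$, $s_0:=\epsilon^2$ and $s_1:=4\epsilon^2$.

Let $x,y\in M$ satisfy $\dist(f(x),f(y))<\epsilon$. Choose a smooth path $(y_\theta)_{0\le\theta\le1}$ in $M$ from $x$ to $y$. Since $X$ is simply connected, there is a Lipschitz map $(\theta,t)\mapsto\gamma_\theta(t)$ from $[0,1]^2$ to $X$ such that $\gamma_\theta$ joins $f(x)$ to $f(y_\theta)$, the curve $\gamma_0$ is constant, and $\gamma_1$ is a minimizing geodesic. Let $\kappa$ be its Lipschitz constant. Put $b:=\kappa^2+1$, and fix $n\ge2$ with $n>(b+2)/\iota^2$. Sampling the curves $\gamma_\theta$ at the times $j/n$, we get a path in $N_n$ along which $u\le\kappa^2$. Its endpoints lie in $\{u\le s_0\}$, over $(x,x)$ and $(x,y)$.

Let $h$ be given by Lemma \ref{le_exhaustion}, and put $w(x',y'):=c\,(h(x')+h(y'))$. Choose $c>0$ so small that $w<1$ along this path and that $w$ satisfies the bounds of Proposition \ref{pro_index} for the parameters $s_0$ and $b+2$. Then $\lambda w$ satisfies them too, for $0<\lambda\le1$.

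The subset of $M\times X^{n-1}\times M$ defined by $u+w\le b+2$ is compact. By the choice of $n$, it is contained in $N_n$. So Proposition \ref{pro_morse} applies, and the two endpoints are joined in $\{u<s_1\}$. Along the projection $(x_t,y_t)$ of the new path, we have $\dist(f(x_t),f(y_t))<2\epsilon=r/C$. By Lemma \ref{le_criterion}, $f$ is a closed embedding.

By Lemma \ref{le_examples}, all the leaves of a lamination of codimension $p$ in $X$ are therefore compact. Suppose that $M_1$ and $M_2$ are two different leaves. For $n$ large, $u$ attains its minimum on $N_n$, and this minimum is $\dist(M_1,M_2)^2>0$. A minimum has index $0$. This contradicts Proposition \ref{pro_index} with $w=0$.
\endproof

\begin{remark}\label{re_nonkahler}\rm
The metric $|dz|^2/|z|^2$ on $\C^{m+1}\setminus\{0\}$ has curvature $R_e=|e|^2\Lv\log|z|^2$, which is semi-positive of rank $m$. A Calabi-Eckmann manifold $S^{2m+1}\times S^{2m'+1}$ is a quotient of the product of two such spaces by an isometric action of $\C$. As curvature increases in quotient bundles, it is semi-positive of rank at least $\min(m,m')$. So Theorem \ref{th_2} applies to these non-K\"ahler manifolds when $2p<\min(m,m')$.

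The same metric shows that simple connectedness is needed. The Hopf manifold $(\C^k\setminus\{0\})/(z\sim2z)$ has semi-positive curvature of rank $k-1$, and it contains the Levi-flat hypersurface $\{\operatorname{Im}z_1=0\}$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ba} W. Barth, \emph{Fortsetzung meromorpher Funktionen in Tori und komplex-projektiven R\"aumen}, Invent. Math. 5 (1968), 42--62.

\bibitem{Br} J. Brinkschulte, \emph{Nonexistence of higher codimensional Levi-flat CR manifolds in symmetric spaces}, J. Reine Angew. Math. 604 (2007).

\bibitem{CLS} C. Camacho, A. Lins Neto and P. Sad, \emph{Minimal sets of foliations on complex projective spaces}, Publ. Math. Inst. Hautes \'Etudes Sci. 68 (1988), 187--203.

\bibitem{CS} J. Cao and M.-C. Shaw, \emph{The $\bar\partial$-Cauchy problem and nonexistence of Lipschitz Levi-flat hypersurfaces in $\mathbb{C}P^n$ with $n\ge3$}, Math. Z. 256 (2007), 175--192.

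\bibitem{DS} T.-C. Dinh and N. Sibony, \emph{Density of positive closed currents, a theory of non-generic intersections}, J. Algebraic Geom. 27 (2018), 497--551.

\bibitem{FM} F. Fang and S. Mendon\c ca, \emph{Complex immersions in K\"ahler manifolds of positive holomorphic $k$-Ricci curvature}, Trans. Amer. Math. Soc. 357 (2005), 3725--3738.

\bibitem{FS} J. E. Forn\ae ss and N. Sibony, \emph{Riemann surface laminations with singularities}, J. Geom. Anal. 18 (2008), 400--442.

\bibitem{FSW} J. E.ornaess, N. Sibony and E. F. Wold, \emph{Examples of minimal laminations and associated currents}, Math. Z. 269 (2011), 495--520.

\bibitem{Fr} T. Frankel, \emph{Manifolds with positive curvature}, Pacific J. Math. 11 (1961), 165--174.

\bibitem{FH} W. Fulton and J. Hansen, \emph{A connectedness theorem for projective varieties, with applications to intersections and singularities of mappings}, Ann. of Math. 110 (1979), 159--166.

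\bibitem{FL} W. Fulton and R. Lazarsfeld, \emph{Connectivity and its applications in algebraic geometry}, Lecture Notes in Math. 862, Springer, 1981, 26--92.

\bibitem{Ghys} \'E. Ghys, \emph{Laminations par surfaces de Riemann}, Panor. Synth\`eses 8 (1999), 49--95.

\bibitem{Gl} J. Globevnik, \emph{A complete complex hypersurface in the ball of $\mathbb{C}^N$}, Ann. of Math. 182 (2015), 1067--1091.

\bibitem{Halic} M. Halic, \emph{Subvarieties with $q$-ample normal bundle and $q$-ample subvarieties}, arXiv:1511.07524.

\bibitem{Kaufmann} L. Kaufmann, \emph{Self-intersection of foliation cycles on complex manifolds}, Internat. J. Math. 28 (2017).

\bibitem{LN} A. Lins Neto, \emph{A note on projective Levi flats and minimal sets of algebraic foliations}, Ann. Inst. Fourier 49 (1999), 1369--1385.

\bibitem{Mi} J. Milnor, \emph{Morse theory}, Ann. of Math. Studies 51, Princeton Univ. Press, 1963.

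\bibitem{NW} L. Ni and J. Wolfson, \emph{The Lefschetz theorem for CR submanifolds and the nonexistence of real analytic Levi flat submanifolds}, Comm. Anal. Geom. 11 (2003), 553--564.

\bibitem{Om} H. Omori, \emph{Isometric immersions of Riemannian manifolds}, J. Math. Soc. Japan 19 (1967), 205--214.

\bibitem{Ro} H. Rossi, \emph{Continuation of subvarieties of projective varieties}, Amer. J. Math. 91 (1969), 565--575.

\bibitem{SW} R. Schoen and J. Wolfson, \emph{Theorems of Barth-Lefschetz type and Morse theory on the space of paths}, Math. Z. 229 (1998), 77--89.

\bibitem{Siu} Y.-T. Siu, \emph{Nonexistence of smooth Levi-flat hypersurfaces in complex projective spaces of dimension $\ge3$}, Ann. of Math. 151 (2000), 1217--1243.

\bibitem{Vu} D.-V. Vu, \emph{Densities of currents and complex dynamics}, arXiv preprint, February 2019.

\end{thebibliography}

\end{document}
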